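\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\title{\bf Reconstruction of a variety from the dimensions of spaces of morphisms in its derived category.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction.}

Bondal and Orlov \cite{BO} showed that a smooth projective variety $X$ with $\omega_X$ or $\omega_X^{-1}$ ample can be recovered from the category $D^b(X)$ together with its translation functor. Later work relaxed the assumptions on the variety \cite{Ba}, \cite{Fa}. The most general statement, due to Ito and Olander \cite{IO}, concerns Gorenstein schemes whose canonical sheaf is nowhere torsion. All these theorems start from an equivalence of categories.

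Are the morphisms and their composition needed at all? We show that in dimension at least two it is enough to know the numbers
$$h(A,B)=\dim\Hom(A,B).$$

Let $X$ be any smooth projective variety of dimension at least two and $X'$ any smooth proper variety, over two arbitrary fields. Our main result, Theorem \ref{main}, says that {\it every bijection between the isomorphism classes of objects of $D^b(X)$ and $D^b(X')$ which preserves $h$ is induced by an exact equivalence}. The equivalence is linear over an isomorphism of the ground fields, which is itself recovered from $h$. Nothing is assumed about the canonical sheaf or the translation functor.

If $\omega_X$ is ample, antiample, or only nowhere torsion, it follows that $X$ and $X'$ are isomorphic schemes, and that the bijection is composed of an isomorphism, a twist and a translation (Theorem \ref{group}). Thus both theorems of \cite{BO} hold for maps which are not given on morphisms. For curves these statements are false.

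One can forget still more. In chapter 2 we keep only the simple objects, and for each pair of them only whether $\Hom(A,B)$ vanishes. If $\omega_X$ is nowhere torsion, this directed graph determines the Zariski topological space of $X$. By a theorem of Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} it then determines, as a scheme, a complex projective variety of dimension at least two.

Several ideas are borrowed. That an object of a {\it given} category is determined by dimensions of spaces of morphisms goes back to Auslander and Bongartz \cite{Bo}. Recovering a variety from pencils of divisors by the fundamental theorem of projective geometry is the method of \cite{BT} and \cite{KLOS}. The passage from an ample sequence to an exact functor follows Lunts and Orlov \cite{LO}, and the induction in the Appendix is modelled on that of \cite{BO}. The form of the main statement is suggested by Wigner's theorem on symmetries of a Hilbert space.

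We do not know whether the graph of chapter 2 can replace $h$ in Theorem \ref{main}, nor whether $h$ determines a curve of genus at least two.

\section{Preliminaries.}

A {\sf variety} is a smooth, proper, geometrically connected scheme over a field. The varieties $X$ and $X'$ are defined over $k$ and $k'$, and each dimension is taken over the respective field. We put $n=\dim X$. The bounded derived category of coherent sheaves $D^b(X)$ is Krull--Schmidt and has the Serre functor $S=(\cdot)\otimes\omega_X[n]$. Points are closed, $\OO_x$ is the skyscraper sheaf of $x$, and $\deg x=[k(x):k]$. If $X$ is projective, $\OO(1)$ is a fixed very ample sheaf.

An object is {\sf simple} if its endomorphism ring is a division ring. A simple sheaf of finite length is a skyscraper, as one sees by mapping its top to its socle. We shall use three more elementary facts.

\medskip
(F1) The number $h(A,\OO_x[j])/\deg x$ is the rank of the term of degree $-j$ in the minimal free complex representing $A$ at $x$. We call these the {\sf Betti numbers} of $A$. They determine the support of $A$.

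(F2) Suppose that the Betti numbers of $A$ vanish for $j\notin[0,n]$ and that the cohomology sheaves $\HH^i(A)$, $i<0$, have finite length. Then $A$ is a sheaf. If the Betti numbers vanish for $j=n$ too, then $A$ has no non-zero subsheaf of finite length. Indeed, such a subsheaf in the lowest cohomology $\HH^{-i}(A)$ gives a non-zero element of $\Hom(\OO_x[i],A)=\Hom(A,\OO_x[n+i])^*$.

(F3) By Krull's intersection theorem, an inclusion of closed subschemes can be tested on finite subschemes. Hence, for a closed subscheme $B$ and an invertible sheaf $N$, there is a finite subscheme $Z\subset B$ with $H^0(I_Z\otimes N)=H^0(I_B\otimes N)$.

\begin{definition}
An {\sf isometry} $G:D^b(X)\to D^b(X')$ is a bijection between the sets of isomorphism classes of objects such that $h(GA,GB)=h(A,B)$ for all $A,B$.
\end{definition}

For an indecomposable object $B$, let $\mu_B(E)$ be its multiplicity in $E$, and let $\delta_B$ be the dimension of $\End B$ modulo its radical. The next lemma uses the Auslander--Reiten triangle \cite{RV}.

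\begin{lemma}\label{AR}
There is an object $M_B$ such that for all $E$
$$h(E,B)+h(E,SB[-1])-h(E,M_B)=\delta_B\bigl(\mu_B(E)+\mu_{B[-1]}(E)\bigr).$$
\end{lemma}
\begin{proof}
Take a non-zero linear form $\lambda$ on $\End B$ which vanishes on the radical. It defines a morphism $B\to SB$, hence a triangle $SB[-1]\to M_B\to B\to SB$. The induced map $\Hom(E,B)\to\Hom(E,SB)=\Hom(B,E)^*$ is the pairing $\lambda(fg)$, whose rank is $\delta_B\mu_B(E)$. The formula follows from the long exact sequence.
\end{proof}

\begin{proposition}\label{basic}
An isometry preserves direct sums, indecomposable objects and simple objects.
\end{proposition}
\begin{proof}
By the lemma, the function $h(E,-)$ determines the sums $\mu_B(E)+\mu_{B[-1]}(E)$. Almost all multiplicities vanish, so it determines $E$. The objects $G(A\oplus B)$ and $GA\oplus GB$ have the same function, and this gives the first two assertions.

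For the third we show that $A\ne0$ is simple if and only if $h(A,A)$ divides every $h(A,E)$. Necessity is clear. Conversely, choose an indecomposable summand $B$ of $A$ such that $B[-1]$ is not a summand. By the lemma $h(A,A)$ divides $\delta_B\mu_B(A)$. This forces $A=B$ and $h(B,B)=\delta_B$.
\end{proof}

We also need a variant of the lemma of Auslander and Bongartz.

\begin{lemma}\label{AB}
Let $\mathcal C$ be the class of torsion-free sheaves, or the class $D^{\ge-a}$ of complexes without cohomology in degrees below $-a$. If $A,B\in\mathcal C$ and $h(A,E)=h(B,E)$ for all $E\in\mathcal C$, then $A\cong B$.
\end{lemma}
\begin{proof}
Let $g:E\to E'$ be a morphism in $\mathcal C$. In the first case the rank of $\Hom(A,g)$ is $h(A,E)-h(A,\ker g)$. In the second case take a triangle $F\to E\to E'$. Then $F\in\mathcal C$, and the rank is an alternating sum of $h(A,E[-i])$, $h(A,F[-i])$, $h(A,E'[-i-1])$ over $i\ge0$. In both cases $\Hom(A,g)$ and $\Hom(B,g)$ have equal ranks.

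Now let $C$ be an indecomposable summand of $A\oplus B$. Choose $g:(A\oplus B)^r\to C$ whose components span the space of those morphisms $A\oplus B\to C$ which are not split epimorphisms. The cokernels of $\Hom(A,g)$ and $\Hom(B,g)$ have dimensions $\delta_C\mu_C(A)$ and $\delta_C\mu_C(B)$. So the multiplicities agree.
\end{proof}

\section{Reconstruction of a variety from the vanishing of morphisms.}

In this chapter we recover the translation functor on skyscrapers, and then the Zariski topology, from the following object.

\begin{definition}
The directed graph $\Gamma(X)$ has as vertices the isomorphism classes of simple objects of $D^b(X)$. It has an arrow from $A$ to $B$ if $\Hom(A,B)\ne0$.
\end{definition}

\begin{proposition}\label{points}
Let $G:\Gamma(X)\to\Gamma(X')$ be an isomorphism of graphs, $n>0$, and put $P_x=G(\OO_x)$. Then $\dim X'=n$, and for all $x\in X$ and $j\in\ZZ$
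$$G(\OO_x[j])\cong P_x[j],\qquad P_x\otimes\omega_{X'}\cong P_x.$$
\end{proposition}
\begin{proof}
The graph of a point has no arrows except loops, so $n'=\dim X'>0$. Put $P_{x,j}=G(\OO_x[j])$, and let $\tau$ be the automorphism $G^{-1}\circ[1]\circ G$ of $\Gamma(X)$.

Step 1. We show that $\tau(\OO_x[j])$ is supported at $x$. Let $z\ne x$, $A=P_{x,j}$, $C=P_{z,i}$. Then $\Hom(A,C)=\Hom(C,A)=0$, and we have to prove $\Hom(C,A[1])=0$.

Suppose that $e:C\to A[1]$ is neither zero nor invertible. In the triangle
$$A\stackrel{a}{\longrightarrow}B\stackrel{b}{\longrightarrow}C\stackrel{e}{\longrightarrow}A[1]$$
both $a$ and $b$ are non-zero, because $A$ and $C$ are indecomposable. Since $A$ is simple, composition with $e$ is injective on $\End A$. Hence $\Hom(B,A)=0$, and $\End B\to\Hom(B,C)$ is injective. The map $\End C\to\Hom(B,C)$ is surjective, as $\Hom(A,C)=0$, and injective, as $C$ is simple. We get an embedding of algebras $\End B\subset\End C$, so $B$ is simple. It has an arrow from $A$, an arrow to $C$, and no arrow to any $P_{w,p}$ with $w\ne x,z$. Therefore $G^{-1}B$ has support $\{x,z\}$. This is impossible for an indecomposable object.

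So every non-zero morphism $P_{z,i}\to P_{x,j}[1]$ is invertible. If one exists, then $\Hom(P_{z,i},P_{x,j+1}[1])=\Hom(P_{x,j},P_{x,j+1})\ne0$. This gives $P_{x,j}\cong P_{x,j+1}$, which is absurd.

Step 2. We show that $\tau(\OO_x[j])=\OO_x[j+c]$ for a constant $c$. Put $A_{x,j}=\tau(\OO_x[j])$. Let $\Delta_{x,j}$ be the set of degrees in which it has cohomology, that is, the set of $d$ for which there is an arrow $\OO_X[-d]\to A_{x,j}$. By Serre duality a vertex has an arrow to $\OO_x[j+n]$ exactly when it receives one from $\OO_x[j]$. Applying $\tau$, we see that the same vertices have arrows to $A_{x,j+n}$ and to $SA_{x,j}$. Hence
\begin{equation}\label{period}
\Delta_{x,j+n}=\Delta_{x,j}-n.
\end{equation}

For $0\le i<n$ put $M_i=\tau(\OO_X[i])$. It has an arrow to $A_{x,j}$ exactly when $j=i$. Choose a point $x_0$ near which all cohomology sheaves of the $M_i$ are free. Since $\Hom(M_i,A_{x_0,i})\ne0$, there is $d_i\in\Delta_{x_0,i}$ such that $\HH^{d_i}(M_i)$ has positive rank. By Lemma \ref{move} of the Appendix, for every $x$,
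\begin{equation}\label{only}
d_i\in\Delta_{x,j}\quad\Longrightarrow\quad j=i.
\end{equation}
Taking $x=x_0$ in (\ref{period}) and (\ref{only}), we find that $d_0,\dots,d_{n-1}$ are distinct modulo $n$. So every integer is uniquely of the form $d_i-rn$, and the same formulas give $\Delta_{x,i+rn}=\{d_i-rn\}$ for every $x$. Thus $A_{x,j}=\OO_x[\pi(j)]$ for a bijection $\pi$ of $\ZZ$ independent of $x$. The arrows $\OO_x[j]\to\OO_x[j+1]$ show that $\pi$ is increasing, so it is a translation.

Step 3. By Serre duality on both varieties, the same vertices have arrows to $G^{-1}(SP_{x,j})$ and to $\OO_x[j+n]$. Testing with the vertices $\OO_z[i]$ and $\OO_X[i]$, we obtain $SP_{x,j}\cong P_{x,j+n}$. Together with Step 2 this gives $S^cP_x\cong P_x[n]$. Comparison of the top cohomology yields $cn'=n$. By symmetry $n$ divides $n'$. Hence $n'=n$ and $c=1$, and both formulas follow.
\end{proof}

\begin{corollary}\label{shift}
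If $X$ is projective and $n>0$, then any isometry $G:D^b(X)\to D^b(X')$ commutes with translation.
\end{corollary}
\begin{proof}
By Proposition \ref{basic}, $G$ induces an isomorphism of graphs. Let $B\in D^b(X')$ be indecomposable, $E=G^{-1}B$ and $E'=G^{-1}(B[-1])$. Transporting Lemma \ref{AR} by $G^{-1}$, we see that
$$\varphi(C)=\sum_i(-1)^i\bigl(\mu_E(C[i])+\mu_{E'}(C[i])\bigr)$$
is a linear combination of Euler forms $\chi(C,F)$. For an indecomposable vector bundle $V$, the polynomial $\varphi(V(j))$ vanishes for almost all $j$, hence for $j=0$. Vector bundles generate $K_0(X)$, so $\varphi=0$. In particular $\varphi(E)=0$, whence $E'\cong E[r]$ for some $r$. Finally,
$$h(E[r],\OO_x[j])=h(B[-1],P_x[j])=h(E,\OO_x[j+1])$$
for all $x$ and $j$. Hence $r=-1$.
\end{proof}

Following \cite{IO}, we call $\omega_X$ {\sf nowhere torsion} if every coherent sheaf $F$ with $F\otimes\omega_X\cong F$ has finite support. Ample and antiample sheaves have this property.

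\begin{theorem}\label{graph}
Let $X$ and $X'$ be projective varieties of positive dimension, one of which has nowhere torsion canonical sheaf. If $\Gamma(X)\cong\Gamma(X')$, then $X$ and $X'$ are homeomorphic in the Zariski topology.

Suppose in addition that both fields have characteristic zero, and that either $n\ge4$, or $n\ge2$ and both fields are uncountable and algebraically closed. Then $X$ and $X'$ are isomorphic as schemes.
\end{theorem}
\begin{proof}
We may assume that $\omega_{X'}$ is nowhere torsion. By Proposition \ref{points} the object $P_x$ has finite support, which is one point $f(x)$ because $P_x$ is simple. Moreover $\Hom(P_x,P_x[j])=0$ for $j<0$. There is a non-zero map from the top cohomology sheaf of $P_x$ to the bottom one, so these lie in the same degree (compare \cite[Proposition 2.2]{BO}). Thus $P_x$ is a translate of $\OO_{f(x)}$.

The map $f$ is injective, since different $P_x$ are orthogonal in all degrees. It is surjective, since every vertex of $\Gamma(X')$ has an arrow to some $P_x[j]$. It carries the support of a simple object $A$ to the support of $GA$. Every irreducible closed subset is the support of a simple sheaf, namely its reduced structure sheaf. So $f$ is a homeomorphism on closed points, and therefore extends to the whole spaces.

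The second assertion is now the theorem of \cite{KLOS}: under the stated conditions on the fields and the dimension, homeomorphic normal, projective, geometrically irreducible varieties are isomorphic as schemes.
\end{proof}

\section{Reconstruction of the derived category from the dimensions.}

In this chapter $X$ is projective, $n\ge2$, and $G:D^b(X)\to D^b(X')$ is an isometry. We write $\wt A=GA$ and $P_x=\wt{\OO}_x$. By Corollary \ref{shift}, $G$ preserves the dimensions of all Ext groups. In particular the Betti numbers of $A$ are read from the spaces $\Hom(\wt A,P_x[j])$, and an object orthogonal to all $P_x[j]$ is zero. For an invertible sheaf $L$, the space $\Hom(\wt L,P_x)$ has dimension one over the division ring $\End P_x$.

The plan is to attach a divisor on $X$ to each morphism between the images of two invertible sheaves. This correspondence respects products and pencils, so it is linear and multiplicative, and we extend it to a functor.

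\begin{lemma}\label{ideal}
For an invertible sheaf $M$ and a finite subscheme $Z\subset X$ there is an exact triangle
$$G(I_ZM)\stackrel{\iota}{\longrightarrow}\wt M\stackrel{v}{\longrightarrow}\wt\OO_Z\longrightarrow G(I_ZM)[1].$$
\end{lemma}
\begin{proof}
First complete a non-zero morphism $u:\wt M\to P_z$ to a triangle $\wt B\to\wt M\to P_z$. Composition with $u$ is a bijection $\End P_z\to\Hom(\wt M,P_z)$. So the long exact sequences show that $B$ has the Betti numbers of $I_z$. By (F1) and (F2), $B$ is a torsion-free sheaf of rank one which fails to be invertible exactly at $z$. Thus $B=I_{Z'}M'$, where $M'$ is invertible and $Z'$ has support $\{z\}$. For any invertible $N$ we have $\Hom(P_z,\wt N[i])=0$ for $i=0,1$, because $n\ge2$. Hence $h(M',N)=h(B,N)=h(M,N)$, and so $M'\cong M$.

Now let $\iota:G(I_ZM)\to\wt M$ be non-zero, with cone $\wt T$. If $u\iota=0$, then there is a non-zero map $I_ZM\to I_{Z'}M$, which implies $z\in Z$. So for $z\notin Z$ the morphism $\iota$ is bijective on $\Hom(-,P_z)$, and $T$ is supported in $Z$. The long exact sequences give $h(T,\OO_x[j])=0$ for $j\notin[0,n]$, and $h(T,\OO_x)\le\deg x$. By (F2), $T\cong\OO_W$ for a finite subscheme $W$.

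For a sheaf $F$ of finite length, $h(F,M)=h(F,M[1])=0$. Therefore
$$h(F,\OO_W)=h(F,I_ZM[1])=h(F,\OO_Z).$$
The choice $F=\OO_{Z\cup W}$ gives $\deg W=\deg Z$. The choice $F=\OO_Z$ then gives $W\subset Z$. So $W=Z$.
\end{proof}

Let $L,M$ be invertible and let $f:\wt L\to\wt M$ be non-zero, with cone $\wt A_f$. At each point $f$ is either bijective or zero on $\Hom(-,P_x)$. Accordingly the minimal complex of $A_f$ at $x$ is zero or has the form $\OO\to\OO$, in degrees $-1,0$. The annihilator of $\HH^0(A_f)$ thus defines a locally principal closed subscheme $D(f)\subset X$.

Denote by $H_Z\subset\Hom(\wt L,\wt M)$ the subspace of morphisms which factor through $\iota$. Since $h(L,\OO_Z[-1])=0$, we have
\begin{equation}\label{dimH}
\dim H_Z=h^0(I_Z\otimes ML^{-1}).
\end{equation}

\begin{proposition}\label{div}
i) $Z\subset D(f)$ if and only if $f\in H_Z$.

ii) The map $f\mapsto D(f)$ is a bijection from $\mathbb P\Hom(\wt L,\wt M)$ to the linear system $|ML^{-1}|$.

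iii) For an invertible $N$ and a non-zero $g:\wt M\to\wt N$ we have $gf\ne0$ and $D(gf)=D(g)+D(f)$.
\end{proposition}
\begin{proof}
i) The inclusion $Z\subset D(f)$ means that $h(A_f,\OO_Z)=\deg Z$. The space $\Hom(\wt A_f,\wt\OO_Z)$ is the kernel of composition with $f$ on $\Hom(\wt M,\wt\OO_Z)$, and the latter has dimension $\deg Z$. So the inclusion means that every morphism $\wt M\to\wt\OO_Z$ kills $f$. Composition with $v$ maps $\End\wt\OO_Z$ injectively to $\Hom(\wt M,\wt\OO_Z)$, because $h(I_ZM[1],\OO_Z)=0$. By dimensions it is bijective. Hence the condition is $vf=0$, that is, $f\in H_Z$.

ii) By i), (\ref{dimH}) and (F3), a non-zero section of $ML^{-1}$ vanishes on $D(f)$. So $D(f)$ is a divisor contained in a member of $|ML^{-1}|$, and $A_f$ is an invertible sheaf on $D(f)$. Since $G$ preserves the Euler form, $\chi(A_f(r))=\chi(M(r))-\chi(L(r))$. Hence $D(f)$ has the same degree as that member and coincides with it.

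Given $D\in|ML^{-1}|$, use (F3) to choose a finite $Z\subset D$ lying in no other member. Then $H_Z$ has dimension one, and by i) we have $D(f)=D$ exactly when $f\in H_Z$.

iii) Outside $D(f)\cup D(g)$ the morphism $gf$ is bijective on $\Hom(-,P_x)$, so it is non-zero. The triangle $\wt A_f\to\wt A_{gf}\to\wt A_g$ gives
$$h(A_{gf},T)\le h(A_f,T)+h(A_g,T)$$
for every $T$. For $T=\OO/\mathfrak m_x^r$ we have
$$h(A_f,T)=\deg x\cdot\operatorname{mult}_xD(f)\cdot\frac{r^{n-1}}{(n-1)!}+O(r^{n-2}).$$
Taking $x$ general on each component, we get $D(gf)\le D(f)+D(g)$. By ii) the two sides are linearly equivalent, hence equal.
\end{proof}

Let $\psi:\mathbb P\Hom(L,M)\to\mathbb P\Hom(\wt L,\wt M)$ be the inverse of the bijection in ii). By iii) it respects composition.

\begin{proposition}\label{lines}
The map $\psi$ takes collinear points to collinear points.
\end{proposition}
\begin{proof}
Consider first a pencil spanned by sections $s,s'$ whose divisors have no common component, and assume $H^1(LM^{-1})=0$. Let $B$ be its base scheme. The Koszul sequence
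$$0\to LM^{-1}\to\OO^2\to I_B\otimes ML^{-1}\to0$$
shows that $h^0(I_B\otimes ML^{-1})=2$. By (F3) there is a finite $Z\subset B$ with $\dim H_Z=2$. By Proposition \ref{div}, $\psi$ maps the pencil into the line $\mathbb PH_Z$.

In general, suppose that $\psi(a),\psi(b),\psi(a+b)$ are not collinear. Fix a non-zero $t_0\in H^0(\OO(1))$. On each component of the divisor of $t_0ab(a+b)$ choose a point whose residue field has more than two elements. Let $r$ be large and $t=t_0^r$. Then $H^1(LM^{-1}(-r))=0$, and there is $c\in\Hom(L,M(r))$ such that neither $c$ nor $ta+c$ vanishes at any chosen point. The first case applies to the three pencils
$$\langle ta,c\rangle,\qquad\langle tb,c\rangle,\qquad\langle t(a+b),ta+c\rangle=\langle ta+c,tb-c\rangle.$$
The first two show that $\psi(ta+c)$ and $\psi(tb-c)$ lie in the span of $\psi(ta)$, $\psi(tb)$, $\psi(c)$. The third shows that $\psi(t(a+b))$ lies there too.

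Composition with $\psi(t)$ is injective and linear, so $\psi(ta),\psi(tb),\psi(t(a+b))$ are not collinear. Hence $\psi(c)$ lies in their span and factors through $\psi(t)$. By Proposition \ref{div}, $c$ is then divisible by $t$. This contradicts the choice of $c$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a projective variety of dimension at least two over $k$, let $X'$ be a variety over $k'$, and let $G:D^b(X)\to D^b(X')$ be an isometry. Then there are an isomorphism of fields $\sigma:k\to k'$ and a $\sigma$-linear exact equivalence $\Phi:D^b(X)\to D^b(X')$ such that $GA\cong\Phi A$ for every object $A$.
\end{theorem}
\begin{proof}
Step 1. Let $\LL$ be the full subcategory with objects $\OO(i)$, $i\in\ZZ$, and put $L_i=G\OO(i)$. We turn $G$ into a functor on $\LL$.

We use the fundamental theorem of projective geometry \cite[Theorem 2.26]{Ar}. It says that a bijection between the projectivizations of two vector spaces of the same finite dimension $\ge3$, which takes collinear points to collinear points, comes from a semilinear isomorphism. For $i<j$ it lifts $\psi$ to an isomorphism
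$$\Psi_{ij}:\Hom(\OO(i),\OO(j))\longrightarrow\Hom(L_i,L_j)$$
over an isomorphism of fields $\sigma_{ij}$.

For $i<j<m$ the elements $\Psi_{im}(ts)$ and $\Psi_{jm}(t)\Psi_{ij}(s)$ are proportional. Two injective semilinear maps with proportional values on a space of dimension $\ge2$ differ by a constant factor. Applying this in $s$ and in $t$, we find that all $\sigma_{ij}$ are equal to one $\sigma$, and that $\Psi_{im}(ts)=c_{ijm}\Psi_{jm}(t)\Psi_{ij}(s)$ with constants $c_{ijm}$.

Fix a non-zero $t_0\in H^0(\OO(1))$. Rescale $\Psi_{ij}$ so that $\Psi_{ij}(t_0^{j-i})$ is the composite of the morphisms $\Psi_{p,p+1}(t_0)$. Then all $c_{ijm}=1$. Since $\End L_i=k'$ and $\Hom(L_i,L_j)=0$ for $i>j$, we obtain a fully faithful $\sigma$-linear functor $\Psi:\LL\to D^b(X')$. From now on we identify $k'$ with $k$ by $\sigma$.

Step 2. We extend $\Psi$ to an exact functor, as in \cite{LO}. Let $\mathcal B$ be the full DG subcategory with objects $L_i$ in a DG enhancement of $D^b(X')$. There are no negative Ext groups between the $L_i$. So in the diagram $\LL\leftarrow\tau_{\le0}\mathcal B\to\mathcal B$ the left arrow is a quasi-equivalence. Passing to twisted complexes, we extend $\Psi$ to an exact functor on the homotopy category $\mathcal K$ of bounded complexes of finite sums of the $\OO(i)$.

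Let $K$ be the Koszul complex of a basis of $H^0(\OO(1))$. We claim that $\Psi K(i)=0$. Given $x$, choose a member $s$ of the basis which does not vanish at $x$. The morphism $s:K(i-1)\to K(i)$ is homotopic to zero, so $K(i)$ is a summand of its cone. This cone is an iterated extension of translates of the complexes $\OO(j)\stackrel{s}{\to}\OO(j+1)$. Their images are orthogonal to all $P_x[p]$, because $x\notin D(\Psi s)$. So $\Psi K(i)$ is orthogonal to all $P_x[p]$, and the claim follows.

The category $\mathcal K$ consists of the compact objects in the derived category of graded modules over $\bigoplus_iH^0(\OO(i))$. The $K(i)$ generate the localizing subcategory of complexes with torsion cohomology, and the quotient is $D({\rm Qcoh}\,X)$. By Neeman's localization theorem \cite[Theorem 2.1]{Ne}, $D^b(X)$ is therefore the idempotent completion of the quotient of $\mathcal K$ by the thick subcategory generated by the $K(i)$. As $D^b(X')$ is idempotent complete, $\Psi$ induces an exact functor $\Phi:D^b(X)\to D^b(X')$ which agrees with $\Psi$ on $\LL$.

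Step 3. We show that $\Phi$ is an equivalence. Fix $j$. For $i\ll0$ it is bijective on $\Hom(\OO(i),\OO(j)[p])$: for $p=0$ by Step 1, and for $p\ne0$ because both spaces vanish. Any $n+1$ consecutive sheaves $\OO(i)$ generate $D^b(X)$ as a thick subcategory \cite[Theorem 4]{Or}. Using this in the first argument and then in the second, we see that $\Phi$ is fully faithful.

Let $z\ne x$, and take a hypersurface section $D$ containing $x$ but not $z$. The sheaf $\OO_x$ is a summand of $\OO_x\otimes^{\bf L}\OO_D$, so it lies in the thick subcategory generated by the $\OO_D(i)$. We have
\begin{equation}\label{cone}
\Phi(\OO_D(i))=\wt A_f\quad\mbox{for some $f$ with }D(f)=D.
\end{equation}
Hence $\Phi\OO_x$ is orthogonal to all $P_z[p]$, and $T=G^{-1}\Phi\OO_x$ is supported at $x$. Moreover $h(\OO_X[p],T)=h(\OO_X[p],\OO_x)$ for all $p$. Thus $T=\OO_x$, that is, $\Phi\OO_x\cong P_x$.

The image of $\Phi$ is admissible, since $D^b(X)$ is saturated \cite{BK}. Its left orthogonal is orthogonal to all $P_x[p]$, hence zero. So $\Phi$ is an equivalence.

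Step 4. The isometry $G_0=\Phi^{-1}G$ of $D^b(X)$ fixes all $\OO(i)$ and $\OO_x[j]$. So it preserves Betti numbers, and for a finite subscheme $Z$ we have $G_0\OO_Z=\OO_W$ with $\deg W=\deg Z$. By (\ref{cone}), $h(A_f,\OO_Z)=h(\OO_D(i),\OO_W)$. This means that $Z$ and $W$ lie in the same hypersurface sections, so $W=Z$. By Proposition \ref{ext} of the Appendix, $G_0$ is the identity.
\end{proof}

\section{Group of isometries.}

We now impose the condition on the canonical sheaf. Let ${\rm Aut}\,X$ be the group of all automorphisms of the scheme $X$, not necessarily trivial on $k$.

\begin{theorem}\label{group}
Let $X$ be a projective variety of dimension at least two whose canonical sheaf is nowhere torsion, for example ample or antiample. Let $X'$ be a variety over any field. Then every isometry $D^b(X)\to D^b(X')$ has the form
$$A\longmapsto f_*A\otimes L[r],$$
where $f:X\to X'$ is an isomorphism of schemes, $L$ is an invertible sheaf and $r\in\ZZ$. The group of isometries of $D^b(X)$ is ${\rm Aut}\,X\ltimes({\rm Pic}\,X\oplus\ZZ)$.
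\end{theorem}
\begin{proof}
Identify the fields by $\sigma$. By Theorem \ref{main} the isometry is induced by a $k$-linear exact equivalence. Such an equivalence has the stated form on objects by \cite[Theorems 2.5, 3.1]{BO} if $\omega_X$ is ample or antiample, and by \cite[Theorem 1.2]{IO} if it is nowhere torsion.

It remains to see that only the trivial triple $(f,L,r)$ fixes all objects. The object $\OO_X$ gives $L=\OO_X$ and $r=0$. Then $f$ fixes every divisor, so it multiplies every rational function by a constant. Comparing $g$ and $g+1$, we see that it fixes every non-constant $g$. Hence $f={\rm id}$.
\end{proof}

The isomorphism of fields cannot be dispensed with, because conjugate varieties have the same function $h$. If $G$ comes from a $k$-linear equivalence, graded or not, then that equivalence induces $\psi$ by Proposition \ref{div}. In this case $\sigma={\rm id}$ and $f$ is defined over $k$.

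The bound on the dimension is sharp. On a curve over an algebraically closed field, every object is a sum of translates of vector bundles and of sheaves $\OO_{mx}$. The numbers $h$ depend on the points $x$ only through their coincidences. So any permutation of the points defines an isometry fixing all vector bundles. In positive genus a non-trivial permutation is not induced by an exact equivalence, since an equivalence fixing $\OO$ and $\OO(x)$ fixes $\OO_x$. In genus zero the same description shows that the projective lines over $\overline{\mathbb Q}$ and $\overline{\mathbb F}_p$ have isometric derived categories.

\section*{Appendix.}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

Here we prove the semicontinuity statement used in chapter 2, and then show that an isometry is determined by its values on a small family of sheaves.

\begin{lemma}\label{move}
Let $M,A\in D^b(X)$, with $A$ supported at a point $x$. If $\HH^d(M)$ has positive rank and $\HH^d(A)\ne0$ for some $d$, then $\Hom(M,A)\ne0$.
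\end{lemma}
\begin{proof}
We move $A$ to a generic position. Write the completed local ring at $x$ as $R=\kappa[[t_1,\dots,t_n]]$. Represent $M$ over $R$ by a bounded complex $F$ of finite free modules, and $A$ by a bounded complex of modules of finite length. Put $R'=\kappa[[u_1,\dots,u_n]]$, and let $R$ act on $A'=A\otimes_\kappa R'$ by $t_i\mapsto t_i\otimes1+1\otimes u_i$. Then $C=\Hom_R(F,A')$ is a bounded complex of finite free $R'$-modules. The zeroth cohomology of its closed fibre is $\Hom(M,A)$.

Let $Q,Q'$ be the fraction fields of $R,R'$. A non-zero $g\in R$ acts on $A'\otimes_{R'}Q'$ as $g(u)$ plus a nilpotent operator, hence invertibly. So this is a complex of $Q$-vector spaces, and
$$H^0(C\otimes_{R'}Q')=\bigoplus_p\Hom_Q\bigl(H^p(F\otimes_RQ),\,H^p(A)\otimes_\kappa Q'\bigr)\ne0.$$
The lemma follows by semicontinuity.
\end{proof}

From now on $X$ is projective and $n\ge2$. The next lemma is the usual construction of a Bourbaki sequence, with a proof valid over finite fields.

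\begin{lemma}\label{bour}
Let $E$ be a torsion-free sheaf of rank at least two. For arbitrarily large $N$ there is an embedding $\OO(-N)\to E$ with torsion-free cokernel.
\end{lemma}
\begin{proof}
The sheaf $E$ is locally free in codimension one, and all points below are chosen where it is free. The values of a section of high degree can be prescribed at finitely many points. So there are generically independent sections $e_1$ of $E(a)$ and $e_2$ of $E(b)$ which do not vanish on a common divisor. On each prime divisor along which $e_1\wedge e_2=0$, choose a point $x_i$ where they are not both zero.

Take a form $p$ of degree $c>0$ which is non-zero at all $x_i$. For $r\gg0$ take a form $q$ of degree $rc+a-b$ which has no common component with $p$ and vanishes at $x_i$ exactly when $e_1(x_i)\ne0$. The section $p^re_1+qe_2$ of $E(N)$, $N=rc+a$, vanishes on no divisor. The saturation of its image agrees with the invertible sheaf $\OO(-N)$ in codimension one, hence everywhere.
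\end{proof}

\begin{proposition}\label{ext}
An isometry $G$ of $D^b(X)$ which fixes all $\OO(i)$, and all $\OO_Z$ with $Z$ finite, is the identity.
\end{proposition}
\begin{proof}
By Corollary \ref{shift}, $G$ commutes with translation. So it preserves Betti numbers and supports. It also preserves the degrees in which an object has cohomology, since these are detected by the $\OO(i)[p]$ with $i\ll0$. Hence it preserves sheaves, their ranks, and the classes of torsion and torsion-free sheaves.

Step 1. Let $M$ be invertible. Then so is $GM$. Take a non-zero $f:\OO(-N)\to GM$. Its cone is $GA_f$, and $h(GA_f,\OO_Z)=h(A_f,\OO_Z)$ for all finite $Z$. So $D(f)$ is the divisor of zeros of $f$, and Proposition \ref{div} gives $GM\cong M$. In the triangle of Lemma \ref{ideal} the first term is a sheaf, so $v$ is surjective and $G(I_ZM)\cong I_ZM$.

Any torsion-free sheaf of rank one is $I_BM$ with $B$ of codimension at least two. Its morphisms to invertible sheaves determine $M$, and it has a non-zero morphism to $I_ZM$ exactly when $Z\subset B$. Hence $G$ fixes it.

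For the remaining steps note that, if $A$ has no cohomology in positive degrees, then
\begin{equation}\label{van}
\Hom(A,\OO(-N))=\Hom(A,\OO(-N)[1])=0\qquad\mbox{for }N\gg0.
\end{equation}
This follows from Serre duality and Serre vanishing, because $n\ge2$.

Step 2. Let $A$ and $E$ be torsion-free. If $E$ has rank one, then $h(A,E)=h(GA,E)$ by Step 1. If the rank is greater, divide $E$ by a subsheaf $\OO(-N)$ from Lemma \ref{bour}. By (\ref{van}) this changes neither number. By induction on the rank the equality holds for all $E$, and Lemma \ref{AB} gives $GA\cong A$.

Step 3. We prove by induction on $a\ge0$ that $G$ fixes every $A$ with cohomology in $[-a,0]$, and so every translate of such an object. By Lemma \ref{AB} it suffices to show $h(A,E)=h(GA,E)$ for $E\in D^{\ge-a}$. Neither number changes if we replace $E$ by its truncation in degrees $\le0$.

For $N\gg0$ choose a morphism $\OO(-N)^r\to E$ which is surjective on $\HH^0$, and let $E'$ be its cone. By (\ref{van}), neither number changes if we replace $E$ by $E'$. If $a=0$, then $E'$ is a translate of a torsion-free sheaf. If $a>0$, then its cohomology lies in $[-a,-1]$. In both cases $GE'\cong E'$, which gives the required equality.
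\end{proof}

\end{document}
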